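\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Fa}{\mathfrak a}
\newcommand{\Fb}{\mathfrak b}
\newcommand{\Fc}{\mathfrak c}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fh}{\mathfrak h}
\newcommand{\Fs}{\mathfrak s}
\newcommand{\Ft}{\mathfrak t}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CL}{\mathcal L}
\newcommand{\CS}{\mathcal S}
\newcommand{\CW}{\mathcal W}
\newcommand{\RU}{\mathrm U}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\reg}{\mathrm{reg}}
\renewcommand{\Re}{\operatorname{Re}}
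\newcommand{\LG}{{}^LG}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\vphi}{\varphi}
\newcommand{\pa}[2]{\langle #1,#2\rangle}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defin}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Epsilon dichotomy for multiplicity-free quantizations]{Multiplicity-free quantizations over $\BR$: epsilon dichotomy and its converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an epsilon dichotomy for tempered unitary modules over a quantization of a multiplicity-free Hamiltonian variety of an arbitrary real reductive group. The variety may be singular and need not be polarized. For hyperspherical varieties we show that the dichotomy is also sufficient for occurrence. Conversely, for groups with discrete series, every anomaly-free symplectic representation of the $L$-group governs such a dichotomy.
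\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a quasi-split connected reductive group over $\BR$. For $G=\SO(W)\times\SO(V)$, Gross and Prasad \cite{GP} predicted that a restriction problem selects one member of each generic Vogan $L$-packet, and that this member is computed by the root numbers of one symplectic representation of $\LG$. Chen and Luo \cite{CL} proved the root number rule for tempered parameters over $\BR$. Similar rules are now known or expected for a list of other models. Two questions lie behind the list.
\begin{enumerate}
\item Which property of a branching problem forces such a rule?
\item Which symplectic representations of $L$-groups arise?
\end{enumerate}
We answer both for the spectral decomposition of unitary representations, away from limits of discrete series.

The property is multiplicity one in the classical limit. Let $\Fc=\Fg^*/\!/G$. We consider filtered $*$-algebras $A\supset U(\Fg)$ with $\gr A=\BC[M]$, where $M$ is a Hamiltonian $G$-variety and the general fiber of $M\to\Fc$ is one free orbit. We call $A$ a \emph{multiplicity-free quantization}. The precise conditions, and the terms \emph{unramified} and \emph{even}, are in Definition \ref{def:quant}. In the Gross--Prasad case, $A$ is the algebra of differential operators on $H\backslash G$, and $L^2(H(\BR)\backslash G(\BR))$ is a unitary $A$-module.

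Let $T$ be a maximal torus and $\Lam=X^*(T)$. Over the regular locus, the fibers of $M\to\Fc$ degenerate in codimension one only along finitely many hyperplanes. Their normals form a multiset $\Phi\subset X_*(T)$ of \emph{walls}, which depends only on the complex variety $M$.

Generic members of the tempered dual come in \emph{series} $\Fs$, each induced from one discrete series of a Levi subgroup. A series determines an involution $\theta$ of $\Lam$, a discrete parameter $\delta\in\Lam^\theta_\BR$, and a character $\chi_\Fs$ of the component group $\CS_\vphi$. This group consists of the elements $\nu(-1)$ with $\nu\in\Lam^\theta$. Roots and walls fixed by $\theta$ are called imaginary. For $\xi\in\Lam_\BR^\theta$ in general position, the dichotomy reads
\begin{equation}\label{eq:main}
\chi_\Fs(\nu(-1))=\kappa(\nu)\,i^{\,e_\xi(\nu)},\qquad
e_\xi(\nu)=\sum_{\mu\in\Phi,\ \pa\mu\xi>0}\pa\mu\nu\qquad(\nu\in\Lam^\theta).
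\end{equation}
Here $\kappa$ is a normalizing character attached to $A$. It depends only on $\theta$ and the imaginary Weyl chamber. If $A$ is unramified and $G$ has a compact Cartan subgroup, all the characters $\kappa$ are evaluation at a single central element of $G$ (Proposition \ref{pro:real}). When the walls are the weights of a symplectic representation $\rho$ of $\LG$, the right side of \eqref{eq:main} is, up to normalization, the root number character $\chi_{\vphi,\rho}$ (Lemma \ref{lem:root}).

\begin{mainthm}\label{thm:A}
Let $A$ be a multiplicity-free quantization. Suppose that a series $\Fs$ of a pure inner form of $G$ occurs in a tempered unitary $A$-module. Then \eqref{eq:main} holds in each of the following cases.
\begin{enumerate}
\item $\delta/|\delta|$ has distance at least $\epsilon$ from the imaginary root hyperplanes and walls, $|\delta|\geq C(A,\epsilon)$, and $\xi$ is close to $\delta$.
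\item $A$ is unramified, $|\pa\mu\delta|\geq C(A)$ for all imaginary $\mu\in\Phi$, and $\xi$ is close to $\delta$.
\item $A$ is unramified and even with center $\lam_0$, $M$ is smooth, $\delta$ is arbitrary, and $\xi$ is close to $\delta-\Re\lam_0$.
\end{enumerate}
\end{mainthm}

The hyperspherical varieties of \cite{BZSV} are built from a reductive subgroup $H$, an $\mathrm{SL}_2$ commuting with it, and a symplectic representation of $H$. They have natural unitary modules $\Pi_\beta$, for $\beta\in H^1(\BR,H)$, induced from Weil representations (Subsection \ref{subsec:hyp}).

\begin{mainthm}\label{thm:B}
Let $M$ be such a variety. Assume that $M\to\Fc$ is a $G$-torsor generically on $\Fc$ and generically on the discriminant, and that the $\Pi_\beta$ are tempered. Then a series occurs in some $\Pi_\beta$ if and only if it satisfies \eqref{eq:main} with $\xi$ close to $\delta-\Re\lam_0$. In that case the Plancherel measure on it is of Lebesgue class outside a proper algebraic subset. If $G$ has a compact Cartan subgroup, the condition is the root number rule of a symplectic representation of $\LG$.
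\end{mainthm}

Corollary \ref{cor:BF} works out one non-polarized case in all ranks, the unitary Bump--Friedberg model proposed in \cite[\S8]{CG}.

The symplectic representations dual to hyperspherical varieties form a short list \cite{MWZ}. Once $M$ may be singular, the list disappears.

\begin{mainthm}\label{thm:C}
Assume that $G$ has a compact Cartan subgroup, and let $\rho$ be any anomaly-free symplectic representation of $\LG$. There are a multiplicity-free quantization $A_\rho$ and a character $\kappa_\rho$, independent of $\vphi$, with the following property. For each pure inner form of $G$, the Hilbert sum of the discrete series $\pi$ with $\chi_\pi=\kappa_\rho\chi_{\vphi_\pi,\rho}$, each taken once, is a unitary $A_\rho$-module.
\end{mainthm}

The proofs use neither endoscopy nor a trace formula. The algebra $A$ contains operators that translate the infinitesimal character by $\nu\in\Lam$. Such an operator, followed by its adjoint, acts by a scalar whose zeros are those of a polynomial $c_\nu(\lam)$. In the unramified case we show that $c_\nu$ is a product of linear factors attached to the walls. Unitarity fixes the sign of the scalar, and this sign detects $\chi_\Fs(\nu(-1))$. The analytic difficulty is that translation moves the continuous spectrum off the unitary axis, where it could interfere with other series. Proposition \ref{pro:transl} shows that it does not.

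The results have the following limits. They concern Plancherel measures, so they do not treat limits of discrete series or $\mathrm{Hom}$-spaces, as \cite{CL} does for its model. Theorems \ref{thm:A} and \ref{thm:B} assume temperedness and do not compute multiplicities. We do not prove in general that $\Phi$ agrees with the dual predicted in \cite{BZSV,MWZ}. We do not claim that $A_\rho$ is unramified.

We now describe earlier work. Besides \cite{CL}, dichotomies over $\BR$ were proved for unitary groups in \cite{He,Xue,CLR}, for symplectic--metaplectic groups in \cite{CCZ}, and for ten further models by Wan and Zhang \cite{WZ1}. A conjecture for strongly tempered spherical varieties is in \cite{WZ2}. Kobayashi and Speh \cite{KS,Ko} used translation functors to show that multiplicities for classical Gelfand pairs are constant between ``fences''. Our walls generalize their fences. The link between spectrum and real points of the moment map is the orbit method; see \cite{NV,HO} for asymptotic forms of it. Theorem \ref{thm:C} is modeled on Coulomb branches \cite{BFN,BDFRT}, and especially on Teleman's Weyl descent and abelianization \cite{Te}. The real structures and unitary modules are what we add.

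\subsubsection*{Organization}
Section \ref{sec:setup} contains the definitions and the comparison with root numbers. Section \ref{sec:walls} constructs the walls and factors $c_\nu$. Section \ref{sec:transl} proves Theorem \ref{thm:A}. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:hyp} and \ref{sec:converse}.

\section{Quantizations, packets and root numbers}\label{sec:setup}

Algebraic groups are identified with their complex points, and $\sigma$ is complex conjugation. A cocycle $\zeta\in Z^1(\BR,G)$ defines a pure inner form $G_\zeta$. We write $W$ for the Weyl group, $\rho_G$ for the half sum of positive roots, $S=\BC[\Ft^*]$, and $Z=S^W$ for the center of $U(\Fg)$. We fix an invariant inner product on $\Lam_\BR$. For $\nu\in\Lam$, let $V_\nu$ be the irreducible representation with extreme weight $\nu$.

\subsection{Multiplicity-free quantizations}

A \textbf{quantization} is an algebra $A$ with a locally finite algebraic action of $G$ and the following data:
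\begin{itemize}
\item an equivariant homomorphism $U(\Fg)\to A$ whose commutators give the action of $\Fg$;
\item a $G$-stable filtration, bounded below on each isotypic component, with $\Fg\subset A_2$, $[A_j,A_k]\subset A_{j+k-2}$, and $\gr A=\BC[M]$ for an irreducible affine variety $M$;
\item a filtered antilinear anti-involution with $(ga)^*=\sigma(g)a^*$ and $X^*=-\sigma(X)$ for $X\in\Fg$.
\end{itemize}
Then $M$ is Poisson and has a real structure. Its moment map $p:M\to\Fg^*$ sends real points to $i\Fg(\BR)^*$. Replacing $a^*$ by $\zeta(a^*)$ gives a quantization for $G_\zeta$.

\begin{defin}\label{def:quant}
The quantization is \textbf{multiplicity-free} if
\begin{enumerate}
\item $M\to\Fc$ is flat, and is a $G$-torsor over a dense open set;
\item over the regular semisimple locus, $M$ is normal and its smooth locus is symplectic.
\end{enumerate}
It is \textbf{unramified} if $M\to\Fc$ is also a torsor at the generic points of the discriminant. It is \textbf{even with center} $\lam_0\in(i\Fg(\BR)^*)^G$ if $X\mapsto -X+2\lam_0(X)$ extends to an equivariant linear anti-automorphism of $A$.
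\end{defin}

A \textbf{unitary module} is a unitary representation $\Pi$ of $G_\zeta(\BR)$ together with a dense, continuously embedded, smooth Fr\'echet subrepresentation $D$. The algebra $A$ must act on $D$ by continuous operators, equivariantly, extending the action of $\Fg$, and with $\pa{af}{f'}=\pa f{a^*f'}$. For example, $A$ may be a quotient of the enveloping algebra of a larger group, and $D$ the smooth vectors of a unitary representation of that group.

\subsection{Series and Vogan packets}

Let $T\subset G_\zeta$ be a maximal torus over $\BR$. Put $\theta=-\sigma$ on $\Lam$ and $\Fa^*=\Lam_\BR^{-\theta}$, so that $i\Ft(\BR)^*=\Lam_\BR^\theta\oplus i\Fa^*$. Each $\nu\in\Lam^\theta$ is a homomorphism $T\to\RU(1)$, and this identifies $H^1(\BR,T)$ with the dual of $\Lam^\theta/(1+\theta)\Lam$. A root or cocharacter is imaginary if $\theta$ fixes it, real if $\theta$ negates it, and complex otherwise.

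Let $\gamma$ be a genuine character of the maximal compact subgroup of the $\rho_G$-cover of $T(\BR)$. Assume that its differential $\delta$ is regular for the imaginary roots. The \textbf{series} $\Fs=(T,\gamma)$ is the family of standard representations $\pi_\Fs(s)$, $s\in i\Fa^*$, with infinitesimal character $\lam=\delta+s$. We also use this notation for complex $s$. Call $s\in i\Fa^*$ \textbf{generic} if $\pa{\alpha^\vee}s\ne0$ for all non-imaginary roots $\alpha$. Then $\lam$ is regular and $\pi_\Fs(s)$ is irreducible. We write $\Fs+\nu$ for $(T,\gamma\nu)$.

We say that $\Fs$ \textbf{occurs} in $\Pi$ if the Plancherel measure of $\Pi$ on $\Fs$ is not carried by a proper algebraic subset of $i\Fa^*$. For a discrete series, this means that it is a direct summand.

We use the following form of Vogan's parametrization; see \cite[\S5.6]{Ka} and \cite[Prop.~3.3.3]{AK}. Fix a Whittaker datum, and hence a real Kostant section. For generic $s$, the map sending a representation to the real orbit of $\lam$ is a bijection from the Vogan packet to the set of real orbits, in all pure inner forms, in the stable class of $\lam$. This set is a torsor under $H^1(\BR,T)=\widehat{\CS}_\vphi$. The character $\chi_\Fs$ is the position of the orbit relative to the one meeting the Kostant section. The references treat discrete series. The general case follows by parabolic induction, because the Kostant sections of $G$ and of a Levi subgroup meet the same real orbits.

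\subsection{The root number character}\label{subsec:root}

Let $\rho$ be a symplectic representation of $\LG=\widehat G\rtimes W_\BR$. We always assume that $\BC^\times\subset W_\BR$ acts through characters $(z/\bar z)^m$ with $m\in\frac12\BZ$. We regard a weight of $\widehat T\times\BC^\times$ as an affine function $\ell=\mu+m$ on $\Ft^*$, with linear part $\mu=\mu_\ell\in X_*(T)$. Call $\ell$ \textbf{half-integral} if $\ell(\rho_G)\in\frac12+\BZ$. As in \cite{BZSV}, $\rho$ is \textbf{anomaly-free} if the sum of $\mu_\ell$ over a half of the weights is congruent modulo $2X_*(T)$ to a central cocharacter.

Let $\vphi$ be the parameter of $\pi_\Fs(s)$. Fix an ordering of $X_*(T)$, and let $L$ be the sum of the weight spaces with $\mu$ imaginary and positive. Through $\vphi$, the group $\BC^\times$ acts on these by $(z/\bar z)^{\ell(\delta)}$. For a suitable additive character $\psi_\BC$ of $\BC/\BR$, the root number of $(z/\bar z)^a$ is $\sgn a$ for $a\in\frac12+\BZ$ and $1$ for $a\in\BZ$ \cite[\S2]{GGP}. Put
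\begin{equation}\label{eq:chi}
\chi_{\vphi,\rho}(\nu)=\varepsilon\big(\tfrac12,L^{\nu(-1)=-1},\psi_\BC\big)
=\prod_{\ell\text{ in }L,\ \ell(\delta)\notin\BZ}\sgn\ell(\delta)^{\pa{\mu_\ell}\nu}\qquad(\nu\in\Lam^\theta).
\end{equation}
The $(-1)$-eigenspace of $\nu(-1)$ on $\rho\circ\vphi$ has the form $\Ind(L^{\nu(-1)=-1})\oplus P\oplus P^\vee$. Hence \eqref{eq:chi} is its root number up to determinant factors, as in the definition of Gross and Prasad. A change of ordering multiplies \eqref{eq:chi} by a character independent of $\delta$.

\begin{lem}\label{lem:root}
Let $\Psi$ be a finite multiset of nonconstant affine functions, stable under $W$, $-1$ and the Galois action, with linear parts $\Phi$.
\begin{enumerate}
\item Suppose that $\Psi$ agrees, with multiplicities modulo $2$, with the nonconstant weights of $\rho$. Suppose that $\pa{\mu_\ell}\xi\,\ell(\delta)\geq0$ for all imaginary $\ell\in\Psi$. Then $i^{e_\xi}/\chi_{\vphi,\rho}$ depends only on $\theta$.
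\item If $G$ has a compact Cartan subgroup and $\Psi$ is half-integral, such a $\rho$ exists.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Real weights contribute $0$ to $e_\xi(\nu)$. Four complex weights $\pm\mu,\pm\theta\mu$ contribute $\pm2\pa\mu\nu$, which modulo $4$ is independent of $\xi$. An imaginary pair $\pm\mu$ contributes $(i\sgn\pa\mu\xi)^{\pa\mu\nu}$ to $i^{e_\xi(\nu)}$. Finally, imaginary weights of $\rho$ with $\ell(\delta)\in\BZ$ have even multiplicity, because $\Ind(z/\bar z)^n$ is orthogonal for $n\in\BZ$.

(2) By unitriangularity, $\Psi$ is the character of a self-dual virtual representation of $\widehat G\times\BC^\times$ whose constituents have half-integral weights. Let $N$ be a constituent with odd coefficient. The Galois action is $-w_0$, so $N$ is conjugate self-dual. It is conjugate symplectic, as one sees on the highest weight line after restricting to a sufficiently regular discrete parameter. For each pair $N\not\simeq N^\vee$, take the symplectic representation $\Ind N$. If $N\simeq N^\vee$, then $m=0$, and $N$ is symplectic because $\pa\mu{2\rho_G}$ is odd. Let the pinned automorphism act on $N$ fixing a highest weight vector. It then fixes a lowest weight vector, so it preserves the form. Let $\rho$ be the sum of these representations.
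\end{proof}

\section{Walls}\label{sec:walls}

In this section and the next, $A$ is a multiplicity-free quantization.

\subsection{The walls of the moment map}

Let $M_T=p^{-1}(\Ft^*_\reg)$. It is a normal irreducible $T$-variety with symplectic smooth locus. It is flat over $\Ft^*_\reg$ and is generically a torsor.

\begin{lem}\label{lem:classical}
There is a finite multiset $\Phi=-\Phi$ of primitive cocharacters, none proportional to a coroot, such that for every $\nu\in\Lam$ the ideal $\BC[M_T]_{-\nu}\BC[M_T]_\nu$ of $\BC[\Ft^*_\reg]$ is generated by
\[
\prod_{\mu\in\Phi,\ \pa\mu\nu>0}\mu^{\pa\mu\nu}.
\]
It is stable under $W$ and $\sigma$. If $M$ is smooth, all multiplicities are one.
\end{lem}

\begin{proof}
By flatness the weight spaces are invertible modules. So it suffices to compute the order of the ideal along a prime divisor $\{f=0\}$. Choose rational $T$-eigenfunctions $r_\nu$ with $r_\nu r_{\nu'}=r_{\nu+\nu'}$. For a component $Y$ of the preimage of the divisor, define $v_Y\in X_*(T)$ by $\pa{v_Y}\nu=\mathrm{ord}_Y r_\nu$.

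The stabilizer of a general point of $Y$ acts symplectically on the tangent space and fixes a hyperplane pointwise. It therefore acts trivially, and so it is trivial. Thus $p$ is submersive there, and $\mathrm{ord}_Yf=1$. By normality, the order of the ideal is $\max_Y\pa{v_Y}\nu-\min_Y\pa{v_Y}\nu$.

Write $\{r_\nu,r_{\nu'}\}=\omega(\nu,\nu')r_{\nu+\nu'}$ with $\omega(\nu,\nu')\in\BC(\Ft^*)$. The functions $r_\nu f^{-\pa{v_Y}\nu}$ are units along $Y$, so their brackets are regular. Hence $\omega\pm v_Y\wedge df/f$ is regular along the divisor, with a sign independent of $Y$. Subtracting gives $(v_Y-v_{Y'})\wedge df=0$ on the divisor. So if the $v_Y$ are not all equal, the divisor is a hyperplane with a primitive normal $\mu$, and the order is $k|\pa\mu\nu|$ for some $k\geq1$. There are finitely many such hyperplanes and the grading permutes them, so they are linear. Include $\pm\mu$ in $\Phi$ with multiplicity $k$. Generically along the hyperplane, $M_T$ is the product of $\{xy=\mu^k\}$ with a smooth variety. This is smooth only if $k=1$.
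\end{proof}

\subsection{Real points}

Let $T\subset G_\zeta$ be defined over $\BR$, and let $\lam\in i\Ft(\BR)^*$ be regular and off the walls. Then $p^{-1}(\lam)$ is a $T$-torsor over $\BR$. Let $o(\lam)\in H^1(\BR,T)$ be its class, and let $\chi_\lam$ be the position of $\lam$ relative to the Kostant section. Twisting by a cocycle in $T$ multiplies both by its class. So $o(\lam)\chi_\lam$ depends only on the image of $\lam$ in $\Fc$.

\begin{pro}\label{pro:real}
For $\nu\in\Lam^\theta$ and $\xi=\Re\lam$ in general position, we have
\[
\pa{o(\lam)\chi_\lam}\nu=\kappa(\nu)\,i^{e_\xi(\nu)},
\]
where $\kappa$ is constant on each connected component of the regular set of $i\Ft(\BR)^*$. If $A$ is unramified and $G$ has a compact Cartan subgroup, every $\kappa$ is evaluation at the same central element.
\end{pro}

\begin{proof}
The sign $\pa{o(\lam)}\nu$ is the sign of $r^*r$ for a local generator $r$ of $\BC[M_T]_\nu$. By Lemma \ref{lem:classical}, it changes by $(-1)^{k\pa\mu\nu}$ across an imaginary wall of multiplicity $k$. So does $i^{e_\xi(\nu)}$. For a real wall we have $\pa\mu\nu=0$, and complex walls have real codimension two. This proves the first assertion.

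Let $A$ be unramified, and let $x\in\Fc$ be a general real point of the component of the discriminant given by a real or imaginary root $\alpha$. Near $x$, the part of $M$ over the Kostant section is a torsor under the smooth group scheme of centralizers. The fiber of this group at $x$ is $\ker\alpha\times\mathbb G_a$. After a twist by some $\eta\in H^1(\BR,\ker\alpha)$, the torsor has a real point over $x$, and hence over all nearby real points. Thus, on both sides of the discriminant, $o(\lam)\chi_\lam$ is the image of $\eta$.

Take $T$ compact and $\alpha$ simple. Then $\pa\eta\alpha=1$. Also $e_\xi(\alpha)=0$, because near $x$ the set of positive walls is stable under $s_\alpha$. So $\kappa$ is trivial on the roots, that is, it is a central element. Now consider any crossing. On the less compact side, $\Lam^\theta$ is replaced by $\Lam^\theta\cap\alpha^\perp$, and on this lattice neither $\pa\eta\cdot$ nor $e_\xi$ changes. Every component is reached from the compact one by such crossings.
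\end{proof}

For each imaginary chamber we fix one chamber for the real roots. This defines the characters $\kappa$ in \eqref{eq:main}. With this choice,
\begin{equation}\label{eq:orbit}
\Fs\text{ satisfies \eqref{eq:main}}\iff o(\xi+s)=1\text{ for general $s$ in the chosen chamber.}
\end{equation}

\subsection{\texorpdfstring{The polynomials $c_\nu$}{The polynomials c}}

For a finite-dimensional representation $V$, put $A(V)=(V\otimes A)^G$. A flat graded module that is bounded below is free. Hence $A^G=Z$, and $A(V)$ is free of rank $\dim V$ as a left or right $Z$-module. For $a=\sum v_j\otimes a_j\in A(V)$ and $b=\sum v'_k\otimes b_k\in A(V^*)$, set
\[
(b,a)=\sum\pa{v'_k}{v_j}\,b_ka_j\in Z .
\]
The same statements hold for the Rees algebra over $\BC[t]$, with $\deg t=1$.

Take $V=V_\nu^*$. Using the right $Z$-action, regard the Rees module of $A(V)$ as a vector bundle on $\Ft^*\times\mathbb A^1$. The commuting operators $a\mapsto(za-az)/t^2$, $z\in Z$, act on it. By Kostant's theorem on tensor products \cite{Kos}, their joint eigenvalues are
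\[
\big(z(\lam+t^2\eta)-z(\lam)\big)/t^2,\qquad\eta\text{ a weight of }V_\nu .
\]
Let $\Omega_\nu$ be the open set where the eigenvalue for $\eta=\nu$ differs from all others. Let $\CL_\nu$ be its generalized eigenbundle on $\Omega_\nu$, and $\pr_\nu$ the projection to it.

The set $\Omega_\nu$ contains $\Ft^*_\reg\times\{0\}$. There the bundle is $(V\otimes\BC[M_T])^T$, and the eigenspaces are given by the weight spaces of $V$. So $\CL_\nu$ is a line bundle. Likewise $A(V^*)$, with the left $Z$-action, contains a line bundle $\CL'_\nu$. Since $(bz,a)=(b,za)$, the pairing splits into a pairing of $\CL'_\nu$ with $\CL_\nu$ and a pairing of their complements.

Let $c_\nu(\lam,t)$ be the homogeneous polynomial defining the closure of the divisor on which the pairing of $\CL'_\nu$ with $\CL_\nu$ vanishes. Put $c_\nu(\lam)=c_\nu(\lam,1)$. These polynomials are defined up to scalars, and $c_{w\nu}(w\lam)=c_\nu(\lam)$. On $\Ft^*_\reg$, the polynomial $c_\nu(\lam,0)$ generates the ideal in Lemma \ref{lem:classical}.

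\begin{pro}\label{pro:factor}
Let $A$ be unramified. There is a multiset $\Psi$ of affine functions, stable under $W$ and $-1$ and with linear parts $\Phi$, such that
\begin{equation}\label{eq:factor}
c_\nu(\lam)=\prod_{\ell\in\Psi}\ \prod_{0\leq j<\pa{\mu_\ell}\nu}\big(\ell(\lam)+j+\tfrac12\big).
\end{equation}
If $M$ is smooth and $A$ is even with center $\lam_0$, then $\ell(\lam)=\pa{\mu_\ell}{\lam-\lam_0}$.
\end{pro}

\begin{proof}
The polynomial $c_\nu(\lam,t)$ divides the Gram determinant of the whole pairing. At $t=0$, this determinant is nonzero wherever $M$ is a torsor, so no coroot divides it. Hence the top-degree part of $c_\nu$ is exactly the product in Lemma \ref{lem:classical}. In particular $c_\nu$ has no factor $\alpha^\vee+m$.

We claim that
\begin{equation}\label{eq:div}
c_{\nu+\nu'}(\lam)\ \text{ divides }\ c_\nu(\lam)c_{\nu'}(\lam+\nu),\qquad c_{-\nu}(\lam+\nu)=c_\nu(\lam).
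\end{equation}
By the last remark, it suffices to check this in the completion $R$ of $S$ at a point $\lam$ with $w\lam-\lam\notin\Lam$ for all $w\neq1$. Identify $R$ with the completion of $Z$ at each $\lam+\eta$, $\eta\in\Lam$. At these characters, translation functors are equivalences \cite{BG}. They are given by bimodules $P_{\eta'\eta}$ with $P_{\eta''\eta'}\otimes P_{\eta'\eta}\simeq P_{\eta''\eta}$. Every Harish-Chandra bimodule with the same pair of generalized characters is $P_{\eta'\eta}\otimes_RB$ for an $R$-module $B$.

Write the components of $A$ as $P_{\eta'\eta}\otimes B_{\eta'\eta}$. Then $B_{\eta+\nu,\eta}$ and $B_{\eta,\eta+\nu}$ are the completions of $\CL_\nu$ and $\CL'_\nu$ at $\lam+\eta$. They are free of rank one, and their product in $B_{\eta\eta}=R$ is generated by $c_\nu(\lam+\eta)$. Both parts of \eqref{eq:div} now follow from associativity.

Fix $\mu\in\Phi$, of multiplicity $k$. Let $c^\mu_\nu$ be the product of those irreducible factors of $c_\nu$ whose top-degree part is divisible by $\mu$. Take $\nu_1,\nu_0\in\Lam$ with $\pa\mu{\nu_1}=1$ and $\pa\mu{\nu_0}=0$. Then $c^\mu_{\nu_0}=1$. By \eqref{eq:div}, $c^\mu_{\nu_1+\nu_0}(\lam)$ divides both $c^\mu_{\nu_1}(\lam)$ and $c^\mu_{\nu_1}(\lam+\nu_0)$. All three top-degree parts are exactly divisible by $\mu^k$, so the three polynomials agree. Thus $c^\mu_{\nu_1}$ is independent of $\nu_1$ and is a polynomial in $\mu$, say $\prod_{j=1}^k(\mu+m_j+\frac12)$. Put the functions $\mu+m_j$ into $\Psi$.

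If $\pa\mu\nu=n>0$, write $\nu$ as a sum of $n$ elements like $\nu_1$. Divisibility and a count of degrees give \eqref{eq:factor}. The second part of \eqref{eq:div} gives $\Psi=-\Psi$.

An anti-automorphism as in Definition \ref{def:quant} exchanges $A(V)$ and $A(V^*)$ in the pairing. So $c_\nu(\lam)=c_{-\nu}(2\lam_0-\lam)$. If all multiplicities are one, this says that $\ell(\lam)=-\ell(2\lam_0-\lam)$ for every $\ell\in\Psi$.
\end{proof}

\section{Translation of the Plancherel measure}\label{sec:transl}

Fix a series $\Fs$ of $G_\zeta$, with discrete parameter $\delta$. Call $\nu\in\Lam$ \textbf{admissible} if $\delta$ and $\delta+\nu$ lie in the same open chamber for the imaginary roots, and $\nu$ or $-\nu$ lies in its closure. Call $\nu$ \textbf{dominant} if $\nu$ itself lies in the closure. Put $V=V_\nu^*$, and let $\nu_\Fa$ be the projection of $\nu$ to $\Fa^*$.

\subsection{The sign of a translation}

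If $\nu\in\Lam^\theta$, then $V$ has an invariant Hermitian form $h$. Let $\epsilon(\nu)$ be the sign of $h$ on the $T$-weight line of weight $-\nu$. For $a=\sum v_j\otimes a_j\in A(V)$, put $a^\dagger=\sum h(\cdot,v_j)\otimes a_j^*\in A(V^*)$.

\begin{lem}\label{lem:sign}
Let $\nu$ be admissible, $s$ generic and $\lam=\delta+s$.
\begin{enumerate}
\item $(\lam,t)\in\Omega_\nu$ for $0\leq t\leq1$.
\item The summand of $V\otimes\pi_{\Fs+\nu}(s+\nu_\Fa)$ with infinitesimal character $\lam$ is $\pi_\Fs(s)$.
\item If $\nu\in\Lam^\theta$ is dominant, the form $h\otimes\pa{\,}{\,}$ is definite on this summand, of sign $\epsilon(\nu)$.
\end{enumerate}
Part (1) holds for any real $\delta$ in the chamber for which $\nu$ is admissible.
\end{lem}

\begin{proof}
Suppose that $\eta=\lam+\nu-w\lam$ is a weight of $V_\nu$. Then $w$ fixes $s$, so it lies in the imaginary Weyl group. Suppose $w\neq1$. If $\nu$ is dominant, then $|\eta|=|\nu+(\delta-w\delta)|>|\nu|$, which is impossible. If $-\nu$ is dominant, the same inequality applies to $-w^{-1}\eta=-\nu+(1-w^{-1})(\delta+\nu)$. So $w=1$. The argument also works with $t^2\nu$ and $t^2\eta$, which gives (1).

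Write $\pi_{\Fs+\nu}$ as induced from a discrete series of a Levi subgroup, and filter $V$ by weights of $\Fa$. By the first paragraph, only the weight $-\nu$ contributes to the infinitesimal character $\lam$. So (2) follows from the translation principle for discrete series \cite{Zu}.

The form in (3) is nondegenerate and invariant on an irreducible unitary representation, so it is definite. The summand comes from the graded piece of $\Fa$-weight zero, and the form on that piece is the induced one. We may therefore assume that the group is connected, $T$ is compact, and the two representations are discrete series.

Let $\tau$ be the highest weight of the lowest $K$-type of $\pi_\Fs$. The $K$-types of $\pi_{\Fs+\nu}$ have highest weights $\tau+\nu+\beta$, where $\beta$ is a sum of positive roots, and $\beta=0$ occurs once. If the $K$-type $\tau$ occurs in the tensor product of $V$ with one of these, then $\nu+\beta$ is a weight of $V_\nu$. Hence $\beta=0$. So the $K$-type $\tau$ lies in the tensor product of the lowest $K$-type of $\pi_{\Fs+\nu}$ with the irreducible $K$-submodule of $V$ containing the weight $-\nu$. On that submodule $h$ is definite, of sign $\epsilon(\nu)$.
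\end{proof}

\subsection{Separation of the series}

Let $\Pi$ be a tempered unitary $A$-module, with Plancherel measure $\varpi$.

\begin{pro}\label{pro:transl}
\begin{enumerate}
\item Let $\mathcal U\subset i\Fa^*$ be the set of generic $s$ such that $c_{\pm\nu}(\delta+s)\ne0$ for all $\nu$ in a fixed basis of $\Lam^{-\theta}$. On the part of $\Fs$ over $\mathcal U$, the measure $\varpi$ is zero or is equivalent to Lebesgue measure.
\item Let $\nu$ be admissible, with $c_\nu$ not identically zero on $\delta+i\Fa^*$. If $\Fs$ occurs, then so does $\Fs+\nu$.
\item Let $\nu\in\Lam^\theta$ be dominant. For $\varpi$-almost all generic $s$ with $c_\nu(\delta+s)\neq0$, the Hermitian form $(a^\dagger,a')$ on the fiber of $\CL_\nu$ at $(\delta+s,1)$ has sign $\epsilon(\nu)$.
\end{enumerate}
\end{pro}

\begin{proof}
Fix an admissible $\nu$ and a generic $s_1$ such that $c_\nu(\lam_1)\ne0$, where $\lam_1=\delta+s_1$. Choose $a\in A(V)$ and $b\in A(V^*)$ such that the rational function $c=(b,\pr_\nu a)$ is nonzero at $\lam_1$. In (3), take $b=a^\dagger$. These elements give equivariant maps
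\[
T_a:D\to V\otimes D,\qquad T_b:V\otimes D\to D,\qquad T_bT_a=(b,a).
\]
Let $f,f'\in C_c^\infty(G_\zeta(\BR),K)D$ have their $K$-types in a fixed finite set.

Let $\CE$ be the algebra of functions on $\Ft^*$ generated by $S$ and the exponentials $e^{\pa x\lam}$, $x\in X_*(T)_\BR$. By Arthur's multiplier theorem \cite{Ar,De}, $\CE^W$ acts on $C_c^\infty(G_\zeta(\BR),K)$, and it acts on each representation through the infinitesimal character. This action commutes with $T_a$.

\emph{Step 1: an identity of measures.} The ring $Z\otimes Z$ acts on $V\otimes D$, the first factor diagonally and the second on $D$. It acts through $\BC[Y]$, where $Y\subset\Fc\times\Fc$ is the reduced union of the images of $\lam\mapsto(\lam,\lam+\eta)$ for the weights $\eta$ of $V_\nu$. This can be checked on generic Verma modules.

By Lemma \ref{lem:sign}(1), the map $\Ft^*/W_\nu\to Y$ is an isomorphism over a neighborhood of the image of $\lam_1$. Both projections to $\Fc$ are \'etale there. Moreover, $\CE^{W_\nu}$ is generated by $\CE^W$ and $S^{W_\nu}$ once the discriminant is inverted. So there is $q\in S^{W_\nu}$ with $q(\lam_1)\neq0$ and the following property. For every $F\in\CE^{W_\nu}$, some $\widetilde F\in\CE^W\otimes Z$ equals $qF$ on this component of $Y$ and vanishes on the others.

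Replace $q$ by a high power. For irreducible $\pi$, the element $\widetilde F$ then acts on $V\otimes\pi$ as $\sum(qF)(\lam)\,e_\lam$. Here $\lam$ runs, modulo $W_\nu$, over the points such that $\lam+\nu$ represents the infinitesimal character of $\pi$, and $e_\lam$ is the projection to infinitesimal character $\lam$. Also $qc$ is a polynomial, and $q(\lam)e_\lam$ is a polynomial in $\lam$ with values in $\mathrm{End}(V)\otimes U(\Fg)$.

We compute $\pa{T_b\widetilde FT_af}{f'}$ in two ways. First, $T_b\widetilde FT_a$ is the multiplier $\sum_{w\in W/W_\nu}(qcF)(w^{-1}\lam)$. Second, we move $T_b$ onto $f'$ and decompose $V\otimes\Pi$ over $\varpi$. This gives
\begin{equation}\label{eq:measures}
\int F\,d\varpi_1=\int F\,d\varpi_2 .
\end{equation}
Here $\varpi_1$ is $qc$ times the spectral measure of $(f,f')$, pulled back to $\Ft^*$. The measure $\varpi_2$ is obtained by integrating over $\pi$ the masses $q(\lam)\pa{e_\lam(T_af)(\pi)}{(T_b^*f')(\pi)}$ placed at the points $\lam$. Both measures are $W_\nu$-invariant, so \eqref{eq:measures} holds for all $F\in\CE$.

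The infinitesimal characters of tempered representations containing given $K$-types lie in finitely many sets $\delta_j+i\Fa_j^*$. Here $\Fa_j^*$ is the $(-1)$-eigenspace of an involution $\theta_j\in W\theta$, and $\delta_j\perp\Fa_j^*$ is real. The measure $\varpi_1$ is carried by such sets, and $\varpi_2$ by their translates by $-\nu$. Both have all moments, because the vectors are smooth.

\emph{Step 2: removing the other subspaces.} Multiply $F$ by a polynomial that is nonzero at $\lam_1$ and vanishes on each of these sets whose complex affine span misses $\lam_1$. For each remaining set, $s_1\in i\Fa_j^*$. Then $\theta\theta_j$ fixes $s_1$, so it lies in the imaginary Weyl group. It commutes with $\theta$, so it is an involution. Hence $\Fa_j^*=\Fa^*\oplus\Fb$, where $\Fb$ is spanned by imaginary roots.

On such a set, the real part of $(\delta,\lam-\delta)$ is constant. It equals
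\[
-(\delta_\Fb,\delta_\Fb)\quad\text{for }\varpi_1,\qquad -(\delta_\Fb,(\delta+\nu)_\Fb)\quad\text{for }\varpi_2,
\]
where the subscript denotes projection to $\Fb$. The roots in $\Fb$ form a root system spanning $\Fb$, and $\delta_\Fb$ and $(\delta+\nu)_\Fb$ lie in the same open chamber for it. So both numbers are negative if $\Fb\neq0$. If $\Fb=0$, then $(\delta,\lam-\delta)$ vanishes identically. Multiply $F$ by $e^{N(\delta,\lam-\delta)}$ and let $N\to\infty$. Only the parts of \eqref{eq:measures} on $\delta+\Fa^*_\BC$ remain.

\emph{Step 3: removing the other series.} Each side is now a finite sum over series. By Lemma \ref{lem:sign}(2), on both sides the integrand at $\delta+s$ depends on $f$ through an intertwining map to a multiple of $\pi_{\Fs'}(s)$, for one of finitely many series $\Fs'$. At $s_1$ these representations are irreducible and inequivalent. Apply Burnside's theorem and Nakayama's lemma on the fixed $K$-types. We obtain an element of the Hecke algebra of $(\Fg,K)$, with coefficients polynomial in $s$, that kills the families $\Fs'\neq\Fs$ and acts on $\Fs$ by a scalar nonzero at $s_1$. Apply it to $f$, absorbing the coefficients into $F$. The result is a polynomial $P$ with $P(\lam_1)\ne0$ such that, for all $F\in\CE$,
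\begin{multline}\label{eq:key}
\int_\Fs(FPc)(\delta+s)\,\pa{f(s)}{f'(s)}\,d\varpi\\
=\int_{\Fs+\nu}(FP)(\delta+s-\nu_\Fa)\,\pa{e_{\delta+s-\nu_\Fa}(T_af)(s)}{(T_b^*f')(s)}\,d\varpi .
\end{multline}

\emph{Step 4: conclusions.} Take $f'=f$. For (1), let $s_1\in\mathcal U$. Apply \eqref{eq:key} with $F$ a polynomial times $e^{\pa x\lam}$, $x\in\Fa$, for the basis elements $\nu$ and their negatives. For some polynomial $P'$ nonzero at $s_1$, the Fourier transform of $P'\|f(s)\|^2d\varpi$ is then $O(e^{-|\pa x\nu|})$ for each basis element $\nu$. So this measure has a real-analytic density on $i\Fa^*$. The vectors $f$ are dense in $\Pi$, so $\varpi$ is absolutely continuous on $\mathcal U$. If $\varpi$ is nonzero there, one of these densities is nonzero, and hence nonzero almost everywhere.

For (2), suppose that $\Fs+\nu$ does not occur. Then multiplying $F$ by a fixed nonzero polynomial kills the right side of \eqref{eq:key}. So near every admissible choice of $s_1$, the measure on $\Fs$ is carried by the zeros of that polynomial. Thus $\Fs$ does not occur.

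In (3) we have $\nu_\Fa=0$, so \eqref{eq:key} is an equality of measures on $i\Fa^*$. Cancel $P$ near $s_1$. By Lemma \ref{lem:sign}(3), the right side has sign $\epsilon(\nu)$. Hence so does $c$, almost everywhere near $s_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{subsec:proofA}

Let $\nu\in\Lam^\theta$. At a point $(\lam,t)\in\Omega_\nu$ with $\lam\in i\Ft(\BR)^*$ and $t$ real, $(a^\dagger,a')$ is a Hermitian form on the line $\CL_\nu$. It is nonzero wherever $c_\nu(\lam,t)\neq0$.

We compute its sign at $t=0$. Choose $x\in p^{-1}(\lam)$ and write $\sigma(x)=ux$ with $u\in T$. The cocycle $u$ represents $o(\lam)$. For $a$ in the fiber of $\CL_\nu$, the vector $a(x)$ has weight $-\nu$, and
\[
(a^\dagger,a)=h(a(x),a(\sigma x))=\nu(u)^{-1}h(a(x),a(x)).
\]
So the sign is $\epsilon(\nu)\pa{o(\lam)}\nu$.

Now let $\Fs$ occur. In each of the three cases, the set $\mathcal U$ is nonempty, as shown below. By Proposition \ref{pro:transl}(1) and (3), for dominant $\nu\in\Lam^\theta$ the sign at $(\delta+s,1)$ is $\epsilon(\nu)$ for almost all $s$ with $c_\nu(\delta+s)\neq0$. By \eqref{eq:orbit}, it suffices to join $(\delta+s,1)$ to a point with $t=0$ and real part in the cone of $\xi$, without meeting $c_\nu=0$, for a set of $\nu$ generating $\Lam^\theta$. Here the \emph{cone of} $\xi$ is cut out by the imaginary roots and walls. The paths below stay in $\Omega_\nu$ by Lemma \ref{lem:sign}(1).

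In case (1), fix a finite dominant generating set. Take $s$ close to $|\delta|s_0$, for a fixed $s_0$ in general position. Then $(\delta+s)/|\delta|$ stays in a compact set on which $c_\nu(\cdot,0)\ne0$. By homogeneity, $c_\nu(\delta+s,t)\neq0$ for $0\leq t\leq1$ once $|\delta|$ is large. This also applies to the finitely many $\nu$ defining $\mathcal U$.

Now let $A$ be unramified. Say that $\xi$ is \textbf{adapted} to $\delta$ if both lie in the same imaginary chamber and
\begin{equation}\label{eq:adapted}
\Re\ell(\delta)>-\tfrac12\quad\text{for all imaginary $\ell\in\Psi$ with }\pa{\mu_\ell}\xi>0 .
\end{equation}
By Proposition \ref{pro:factor}, this holds in cases (2) and (3). We prove \eqref{eq:main} for every adapted $\xi$.

Choose finitely many generators $\nu$ of $\Lam^\theta$ in the cone of $\xi$. Choose $s$ large and general, so that the non-imaginary factors of \eqref{eq:factor} have large imaginary part. For $\nu\in\Lam^{-\theta}$ there are no other factors, so $s\in\mathcal U$. First move $\delta$ to $\delta+R\xi$, with $R$ large. By \eqref{eq:adapted}, the imaginary factors keep positive real part. Then move $t$ from $1$ to $0$. The factors become $\pa\mu\lam+t^2(m+j+\frac12)$, and they remain nonzero. This completes the proof. \qed

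\section{Hyperspherical varieties}\label{sec:hyp}

\subsection{Proof of Theorem \ref{thm:B}}\label{subsec:hyp}

We start from the following data over $\BR$: a reductive subgroup $H\subset G$, a homomorphism $\mathrm{SL}_2\to G$ commuting with $H$, and a symplectic representation $\mathsf S$ of $H$. Let $(e,\mathsf h,f)$ be the triple, $\Fg=\bigoplus\Fg_j$ the grading, and $U=\exp\Fg_{>0}$. Let $\CW$ be the Weyl algebra of $\mathsf S\oplus\Fg_1$.

Let $A$ be the quantum Hamiltonian reduction of $\CD(G)\otimes\CW$ by $HU$ at the character defined by $f$, with the Kazhdan filtration. Since $HU$ acts freely, $\gr A=\BC[M]$ for the smooth affine symplectic variety
\[
M=G\times^H\big(\mathsf S\oplus(\Fh^\perp\cap\Fg^e)\big)
\]
of \cite[\S3]{BZSV}. The map $M\to\Fc$ is equidimensional \cite{Lo}, and it is dominant under our hypotheses. So it is flat.

For each $\beta\in H^1(\BR,H)$, we assume given a genuine unitary character of the metaplectic cover of $H_\beta(\BR)$. We assume that the differentials of these characters are the restriction of one $\lam_0\in(i\Fg(\BR)^*)^G$. They turn the Weil representations into representations $\omega_\beta$ of $H_\beta(\BR)U_\beta(\BR)$. Put
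\[
\Pi_\beta=\Ind_{H_\beta(\BR)U_\beta(\BR)}^{G_\beta(\BR)}\omega_\beta ,
\]
and shift the map $\Fg\to A$ by $\lam_0$. With $D$ the space of Schwartz sections, $\Pi_\beta$ is a unitary $A$-module.

Consider transposition on $\CD(G)$, followed by right translation by $i^{\mathsf h}$, together with multiplication by $\pm i$ on the generators of $\CW$. For the correct sign, this anti-automorphism preserves the span of the equations of the reduction. As $HU$ is unimodular, it descends to $A$. So $A$ is even with center $\lam_0$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Necessity is Theorem \ref{thm:A}(3). The assertion on the measure is Proposition \ref{pro:transl}(1).

Conversely, suppose that a series $\Fs$ of $G_\zeta$ satisfies \eqref{eq:main} for an adapted $\xi$. By \eqref{eq:orbit}, there is a point $x\in M$, real for $G_\zeta$, over a general point $\lam_1=\xi+s_1$. Its image in $G/H$ determines a class $\beta$ mapping to the class of $\zeta$.

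Conjugation by $N^{\mathsf h/2}$ and dilation on $\mathsf S$ identify $\Pi_\beta$ with the representation built from the $N$-th power of the additive character. Use local coordinates on the base and a Schr\"odinger model on the fiber. For $X\in\Fg$, the operator $X/N$ is then a semiclassical differential operator with principal symbol $\pa pX$. Let $u_N$ be a normalized Gaussian wave packet centered at $x$, cut off in the base. For $z\in Z$ homogeneous of degree $d$, we get
\[
\|(N^{-d}z-z(\lam_1))u_N\|\longrightarrow0 .
\]
So for large $N$, the Plancherel measure has positive mass within $o(N)$ of the infinitesimal character $N\lam_1$.

Since $\Pi_\beta$ is tempered and $\lam_1$ is regular, some of this mass lies on a series $\Fs'$ with the same $\theta$. Its discrete parameter is deep in the cone of $\xi$, and the mass lies over the set $\mathcal U$ for $\Fs'$. By Proposition \ref{pro:transl}(1), $\Fs'$ occurs. By necessity, $\chi_{\Fs'}=\chi_\Fs$. So the two series have the same torus and chamber, up to real conjugacy. Every character of the maximal compact subgroup of $T(\BR)$ is algebraic, so $\Fs'=\Fs+\eta$ for some $\eta\in\Lam$.

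Choose $\nu$ such that $\nu$ and $\nu-\eta$ have the same signs as $\xi$ on the imaginary roots and walls. By \eqref{eq:factor} and \eqref{eq:adapted}, $c_{\nu-\eta}$ is not identically zero on $\Fs'$, and $c_\nu$ is not identically zero on $\Fs$. By \eqref{eq:div}, $c_{-\nu}$ is then not identically zero on $\Fs+\nu$. Two applications of Proposition \ref{pro:transl}(2) show that $\Fs+\nu$ occurs, and then that $\Fs$ occurs.

Finally, let $G$ have a compact Cartan subgroup. Suppose that some $\ell\in\Psi$ is not half-integral. Since $\mu_\ell$ is primitive, there is a regular $\delta\in\rho_G+\Lam$ with $|\ell(\delta)|<\frac12$ that is far from the other walls. Points $\xi$ on both sides of this wall are adapted to $\delta$. By what we have just proved, some discrete series with parameter $\delta$ occurs. By Subsection \ref{subsec:proofA}, it satisfies \eqref{eq:main} for both choices of $\xi$. But the two right sides differ by the nontrivial character $(-1)^{\pa{\mu_\ell}\cdot}$. So $\Psi$ is half-integral, and Lemma \ref{lem:root} applies.
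\end{proof}

\subsection{Examples}

For $\SO(n)\subset\SO(n)\times\SO(n+1)$, the map $M\to\Fc$ is a torsor exactly where the two matrices have no common eigenvalue, apart from the forced zero \cite[\S14]{NV}. So $A$ is unramified, and $\Phi$ is the set of weights of the tensor product of the standard representations. Theorem \ref{thm:B} gives the Plancherel form of the Gross--Prasad rule, up to the normalization $\kappa$.

We turn to the unitary Bump--Friedberg model. Let $E$ be a Hermitian space of dimension $n$, and let $y\in\frac12+\BZ$. Consider the orthogonal decompositions $E=E_1\oplus E_2$ with $\dim E_1=\lceil n/2\rceil$. Let $\omega$ be the genuine Weil representation of the double cover of $\RU(E_1)$, and put
\[
\Pi_{E,y}=\bigoplus_{E_1\oplus E_2}\Ind_{\RU(E_1)\times\RU(E_2)}^{\RU(E)}\big((\omega\otimes{\det}^y)\boxtimes1\big),
\]
where the sum is over decompositions up to isometry. A discrete series of $\RU(E)$ is given by its Harish-Chandra parameter $(\lam_1,\dots,\lam_n)$ and the signs $\epsilon_j$ of the Hermitian form on the corresponding eigenlines.

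\begin{cor}\label{cor:BF}
Put $y'=y$ for odd $n$ and $y'=0$ for even $n$. There is a sign $\epsilon$, depending only on $n$ and the choice of $\omega$, such that the discrete series is a summand of $\Pi_{E,y}$ if and only if
\[
\epsilon_j=\epsilon\cdot\sgn\Big((\lam_j-y')\prod_{k\neq j}(\lam_j-\lam_k)(\lam_j+\lam_k-y)\Big)\qquad(1\leq j\leq n).
\]
Thus the rule is given by twisted standard and exterior square root numbers.
\end{cor}

\begin{proof}
Take $G=\RU(n)\times\RU(1)$, and map $H=\RU(E_1)\times\RU(E_2)$ to $\RU(1)$ by $\det_{E_1}^{-1}$. Then $y$ is the parameter of $\RU(1)$, shifted by $\lam_0$. The representations are tempered by \cite{BK} and Herz majorization, since $\Fh^\perp$ contains regular semisimple elements.

Over $\BC$, the stack $M/G$ classifies tuples $(X,\iota,v,w,y)$. Here $\iota$ is an involution with eigenspaces $E_1,E_2$, we have $v\in E_1$ and $w\in E_1^*$, and the diagonal blocks of $X$ are $vw+y$ and $0$. For $y=0$ the equations are
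\[
\iota v=v,\qquad w\iota=w,\qquad X\iota+\iota X=2vw .
\]
Let $P$ be the characteristic polynomial of $X$, and suppose that $P(x)$ and $P(-x)$ are coprime. We show that there is exactly one solution, with no automorphisms.

The subspace $\BC[X]v$ is $\iota$-stable, and on the quotient $\iota$ conjugates $X$ to $-X$. So $v$ is cyclic. The matrix $X'=2vw-X$ has characteristic polynomial $P$, which determines $w$. Then $\iota$ is the unique isomorphism $(X,v)\to(X',v)$.

Conversely, define $w$ and $\iota$ in this way. Then $\iota X'\iota^{-1}=X+2v(w\iota^{-1}-w)$ has characteristic polynomial $P$. So $w\iota=w$, and hence $\iota^2=1$. In the basis $X^jv$, the matrix of $\iota$ is triangular with diagonal entries $(-1)^j$, so its eigenspaces have the right dimensions.

These fibers are therefore free orbits with $X$ regular. By flatness $\BC[M]^G=\BC[\Fc]$, and by Luna's slice theorem $M$ is a torsor near them. The coprime locus meets the discriminant, so $A$ is unramified.

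Splitting off a plane or a line on which $v$ and $w$ vanish produces non-free orbits over the hyperplanes $\lam_j+\lam_k=y$ ($j<k$) and $\lam_j=y'$. So these are walls. Any other wall would meet $y=0$ in one of the same hyperplanes. This would give a wall of multiplicity at least two for the variety defined by the equations with $y=0$. That variety is smooth, so Lemma \ref{lem:classical} excludes this.

Now apply Theorem \ref{thm:B}, with $\kappa$ central. For the generic member, $\epsilon_j$ is a fixed sign times $\sgn\prod_{k\neq j}(\lam_j-\lam_k)$. The condition for the factor $\RU(1)$ only selects its pure inner form, over which we sum.
\end{proof}

\section{Arbitrary symplectic representations}\label{sec:converse}

Let $G$ have a compact Cartan subgroup, and let $\rho$ be anomaly-free. Discrete parameters correspond to regular dominant $\lam\in\rho_G+\Lam$. Let $\Psi$ consist of the nonconstant half-integral weights of $\rho$, together with the functions $\alpha^\vee\pm\frac12$ for all roots $\alpha$. The omitted nonconstant weights have even multiplicity. So the sum of the linear parts over a half of $\Psi$ is still congruent modulo $2$ to a central cocharacter $\mu_0$.

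\subsection{The abelian algebra and Weyl descent}

Index $\Psi$, with multiplicities, by a $W\times\{\pm1\}$-set $I$, and choose a half $I^+$. Let $\CW$ be the Weyl algebra on generators $x_j$, $j\in I$, with $[x_{-j},x_j]=1$ for $j\in I^+$. In $S\rtimes\Lam$, let $u_\nu$ be the element that raises weights by $\nu$. The elements
\[
r_\nu=u_\nu\prod_{\pa{\mu_j}\nu>0}x_j^{\pa{\mu_j}\nu}
\]
commute with $x_jx_{-j}+\frac12-\ell_j$ for $j\in I^+$. Hamiltonian reduction by the latter elements gives an algebra $B=\bigoplus_\nu Sr_\nu$. It is an abelian Coulomb branch algebra \cite[\S4]{BFN}. For $\lam\in\rho_G+\Lam$,
\begin{equation}\label{eq:rr}
(r_{-\nu}r_\nu)(\lam)=\prod_{j\in I^+}\ \prod_{\substack{n\in\BZ\text{ between}\\ \ell_j(\lam)\text{ and }\ell_j(\lam+\nu)}}n .
\end{equation}
A \textbf{cell} is a set of $\lam\in\rho_G+\Lam$ defined by prescribing the signs of all $\ell\in\Psi$. The number \eqref{eq:rr} is nonzero exactly when $\lam$ and $\lam+\nu$ lie in the same cell. So each cell $C$ gives a simple module $N_C$ with one-dimensional weight spaces indexed by $C$. The regular dominant weights form a union of cells.

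The first assertion of the next lemma is a form of Teleman's descent \cite{Te}. We give a direct proof.

\begin{lem}\label{lem:descent}
The action of $W$ on $S$ extends to $B$, with $w(r_\nu)\in\BC^\times r_{w\nu}$. There is a $W$-invariant antilinear anti-involution of $B$, equal to complex conjugation on $S$, such that for $\lam$ and $\lam+\nu$ in one cell,
\begin{equation}\label{eq:Bsign}
\sgn(r_\nu^*r_\nu)(\lam)=i^{\pa{\sum_{\ell(\lam)>0}\mu_\ell-\mu_0}{\nu}}.
\end{equation}
\end{lem}

\begin{proof}
Any symplectic monomial transformation of the $x_j$ that lifts $w$ defines an automorphism of $B$ over $w$. A diagonal transformation $(d_j)$ acts as the element $\prod_{I^+}\mu_j(d_j)$ of $T$.

We use the following consequence of half-integrality. If $s_\alpha\ell=-\ell$, then $\ell=\pa\alpha{\mu_\ell}\alpha^\vee/2$, the integer $\pa\alpha{\mu_\ell}$ is odd, and $\alpha^\vee\in2X_*(T)$.

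Lift a simple reflection $s_\alpha$ as follows. If $s_\alpha j=j$, fix $x_j$. If $s_\alpha j\neq\pm j$, act by an involution on the span of $x_{\pm j},x_{\pm s_\alpha j}$. If $s_\alpha j=-j$, choose any lift on the span of $x_{\pm j}$; its square is $-1$. Two such lifts differ on $B$ by an element of $\alpha^\vee(\BC^\times)$. So any two systems of lifts are conjugate under $T$.

The number of pairs $\pm j$ with $s_\alpha j=-j$ is congruent to $\pa\alpha{\mu_0}=0$ modulo $2$. Each contributes $(\alpha^\vee/2)(-1)$ to the square. So the lift is an involution of $B$.

Let $W'$ be generated by two simple reflections. The failure of their braid relation is an element of $T$ independent of the lifts. It is a product over the orbits $O$ of $W'\times\{\pm1\}$ in $I$. If $O$ has a $W'$-stable half, permutation lifts show that it contributes $1$.

Otherwise, $\ell=\mu$ lies in the span of the two coroots. This is impossible in types $A_2$ and $G_2$, where the half sum of positive roots lies in the root lattice. So the type is $A_1\times A_1$ or $B_2$, and $-1\in W'$. If $O$ is not a free $W'$-orbit, then $\mu$ is a multiple of a coroot, which is long in type $B_2$. One lift is then a Fourier transform in one variable. The other is trivial or interchanges two variables. The braid relation holds.

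If $O$ is free, both lifts are involutions on its span. A lift of $-1$ has square $-1$, so the contribution is $(\sum_{O/\pm}\mu_j)(-1)$. In type $A_1\times A_1$, write $\mu=(a\alpha^\vee+b\beta^\vee)/2$. Half-integrality says that $a+b$ is odd, and the sum is congruent to both $a\alpha^\vee$ and $b\beta^\vee$ modulo $2$. In type $B_2$, let the long coroots be $\pm2e_1,\pm2e_2$ and write $\mu=ae_1+be_2$. Again $a+b$ is odd, so $e_1\in X_*(T)$, and the sum is congruent to $2(a+b)e_1$. In both cases the sum lies in $2X_*(T)$. So $W$ acts.

Put $r_\nu^*=(-1)^{\pa{(\sum_{I^+}\mu_j-\mu_0)/2}\nu}r_{-\nu}$. By \eqref{eq:rr}, this anti-involution satisfies \eqref{eq:Bsign}. That formula is $W$-invariant. Hence the $W$-conjugates of $*$ differ from it by elements of the real vector space $\mathrm{Hom}(\Lam,\BR_{>0})$. Averaging gives an invariant anti-involution with the same signs.
\end{proof}

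\subsection{Proof of Theorem \ref{thm:C}}

Let $N$ be a maximal unipotent subgroup over $\BR$. Let $\CD=\bigoplus_\nu\CD_\nu$ be the algebra of differential operators on $G/N$, graded by the right action of $T$. We use the following facts from \cite[\S3]{BBP} and \cite[\S3]{GR}; see also \cite{GK}. They extend to reductive groups through a central isogeny.
\begin{enumerate}
\item[(a)] $\CD_0=U(\Fg)\otimes_ZS$. The algebra $\gr\CD=\BC[T^*(G/N)]$ is finitely generated, and each weight space is free over $S$. Over $\Ft^*_\reg$, its spectrum is $G\times\Ft^*_\reg$.
\item[(b)] The partial Fourier transforms for the simple roots generate an action of $W$ on $\CD$, the Gelfand--Graev action. It commutes with $G$, fixes $U(\Fg)$, and extends the action on $S$.
\item[(c)] For dominant $\nu$, let $a_\nu\in(V_\nu^*\otimes\CD_\nu)^G$ be given by regular functions. Let $b_\nu\in(V_\nu\otimes\CD_{-\nu})^G$ be the $w_0$-transform of such an element. Then $(b_\nu,a_\nu)$ is a nonzero multiple of $\prod_{\alpha>0}\prod_{j=1}^{\pa{\alpha^\vee}\nu}(\alpha^\vee+j)$.
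\end{enumerate}

\emph{The algebra.} Give an operator of order $d$ in $\CD_\nu$ the degree $2d+\pa{2\rho_G^\vee}\nu$. The Fourier transforms preserve this filtration. Normalize them by a real pinning and a unitary additive character. Then the formal adjoint on $G(\BR)/N(\BR)$ conjugates $s_\alpha$ to $s_{\sigma\alpha}=w_0s_\alpha w_0$. Let $*$ be the formal adjoint followed by $w_0$. It is an anti-involution commuting with $W$. It is complex conjugation on $S$, and it sends $\CD_\nu$ to $\CD_{-\nu}$. Define
\[
\widetilde A=\bigoplus_\nu\CD_\nu\otimes_SB_\nu,\qquad A_\rho=\widetilde A^W,
\]
with the product filtration, where $\deg x_j=1$, and the product anti-involution.

By (a), $\gr A_\rho$ is a finitely generated domain and is flat over $\Fc$. Its cross-section $M_T$ is the part of $\operatorname{Spec}\gr B$ over $\Ft^*_\reg$. This is a torsor off the walls. Generically along each wall, it is the product of $\{xy=\mu^k\}$ with a smooth symplectic variety. Since $\gr B$ is free over $S$, it follows that $M_T$ is normal with symplectic smooth locus. So $A_\rho$ is a multiplicity-free quantization.

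\emph{The modules.} Fix a character $\chi$ of $\CS_\vphi=\Lam/2\Lam$. Let $\pi_\chi(\lam)$ be the corresponding discrete series, and $G_\zeta$ its group. For the generic member, let $T$ be the compact torus; we may take $\zeta\in Z^1(\BR,T)$ representing $\chi$.

The representations $\pi_\chi(\lam)$ all come from one closed $K$-orbit in the flag variety \cite{HMSW}. Hence they are the regular dominant weight spaces of one $\CD$-module. By (c), they lie in a single simple graded subquotient $L_\chi$. A simple graded module is determined by any nonzero weight space. The Hermitian dual of $L_\chi$ has the same weight space $\pi_\chi(\lam)$. So $L_\chi$ has an invariant Hermitian form for the anti-involution twisted by $\zeta$. This form is definite on $\pi_\chi(\lam)$, say of sign $\epsilon_\chi(\lam)$.

Let $\nu$ be dominant, and fix a $G(\BR)$-invariant form $h$ on $V_\nu^*$. Then $h(\cdot,\zeta^{-1}\cdot)$ is $G_\zeta(\BR)$-invariant. With this choice, $a_\nu^\dagger$ is independent of $\zeta$, while the sign of the form on the weight $-\nu$ is multiplied by $\chi(\nu(-1))$. The element $a_\nu^\dagger$ is a multiple of $b_\nu$. By (c), $(a_\nu^\dagger,a_\nu)$ has a constant sign on the dominant cone. Apply Lemma \ref{lem:sign}(3) to
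\[
T_{a_\nu}:\pi_\chi(\lam)\longrightarrow V_\nu^*\otimes\pi_\chi(\lam+\nu).
\]
It gives
\begin{equation}\label{eq:Dsign}
\epsilon_\chi(\lam+\nu)=\kappa_0(\nu)\,\chi(\nu(-1))\,\epsilon_\chi(\lam),
\end{equation}
with $\kappa_0$ independent of $\lam$ and $\chi$. So $\kappa_0$ extends to a character of $\Lam$, and \eqref{eq:Dsign} holds whenever both weights are regular dominant.

Let $C$ be a cell of regular dominant weights. The module $N_C$ has an invariant Hermitian form, whose relative signs are given by \eqref{eq:Bsign}. By \eqref{eq:chi}, these signs are $\kappa_1\chi_{\vphi,\rho}$ for any $\vphi$ with parameter in $C$. The character $\kappa_1$ is independent of $C$, because the functions $\alpha^\vee\pm\frac12$ have constant signs on the regular dominant weights.

Put $\kappa_\rho=\kappa_0\kappa_1$ and take $\chi=\kappa_\rho\chi_{\vphi,\rho}$. By \eqref{eq:Dsign}, the product form on the $\widetilde A$-module
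\[
\bigoplus_{\lam\in C}\pi_\chi(\lam)\otimes N_C(\lam)
\]
is definite. For $a\in\widetilde A_\nu$, we have $a^*a\in U(\Fg)\otimes_ZS$. Also $|\lam|$ is controlled by the Casimir operator. So $a$ is bounded by a Sobolev norm. By local finiteness, it extends continuously to the smooth vectors of the Hilbert completion. Restrict to $A_\rho$, and sum over the finitely many cells belonging to a given pure inner form. This gives the required unitary module. \qed

\end{document}
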